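\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[body={5.5in,8in}, top=1.5in,left=1.50in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Unique continuation for complex Monge-Amp\`ere]{Unique continuation for the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{unique continuation, complex Monge-Amp\`ere equation}
\subjclass[2020]{35B60, 32W20}

\begin{abstract}
We prove that a weak solution of the complex Monge-Amp\`ere equation which agrees with a smooth solution to infinite order at one point agrees with it everywhere, as long as its modulus of continuity is $o(1/|\log t|)$. This covers all Dini continuous solutions. Such solutions can be singular, and we use no information about the size of the singular set. Instead, a counting argument based on the Kiselman-Legendre transform produces a small ball, straddling the boundary of the coincidence set, in which the solution is flat and hence smooth. Without a condition on the modulus, unique continuation is false in every dimension $n\geq 2$, even for a constant right side: the strong form fails for a continuous solution, and the weak form fails for a bounded one.
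\end{abstract}

\maketitle

\section{Introduction}

This paper concerns unique continuation for weak solutions of the complex Monge-Amp\`ere equation
\begin{equation}\label{CMA}
\det(u_{i\bar j}) = f
\end{equation}
in a connected open set $\Omega\subseteq\C^n$, $n\geq2$, where $f$ is smooth and positive. We ask whether a weak solution can agree with a smooth solution on an open set, or to infinite order at a point, without being equal to it. We show that both can happen, and that neither can happen if the weak solution has a logarithmic modulus of continuity.

For two smooth solutions there is nothing to do, since their difference solves a linear elliptic equation with smooth coefficients. The same remark covers any class in which solutions are automatically smooth, such as $W^{2,p}$ with $p>n(n-1)$ (B\l ocki and Dinew~\cite{BlD}) or $C^{1,\alpha}$ with $\alpha>1-2/n$ (Deng et al.~\cite{DHH}). Below these thresholds there are singular solutions, found by B\l ocki~\cite{B} and He~\cite{He}, and the linearized equation degenerates. Mooney~\cite{M} met the same difficulty for the real Monge-Amp\`ere equation, and proved unique continuation by showing that the singular set cannot disconnect the domain; see Lu~\cite{L} for rough right sides. Mooney's argument rests on the geometry of convex functions. The examples of Wang and Wang~\cite{WW1,WW2} show how different the complex case is: with $f=1$, a bounded solution may be discontinuous almost everywhere, and a continuous one with compact sublevel sets may fail to be in $W^{2,1}_{\mathrm{loc}}$.

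\medskip

By a \emph{solution} of \eqref{CMA} we mean a locally bounded plurisubharmonic function which satisfies it in the sense of Bedford and Taylor. The continuous solutions are exactly the viscosity solutions~\cite{EGZ}. Our continuity hypothesis is the following:
\begin{enumerate}
\item[(H)] on each compact subset of $\Omega$, the modulus of continuity $\omega$ of $u$ satisfies
\begin{equation*}
\liminf_{t\to0}\, \omega(t)\log(1/t) = 0.
\end{equation*}
\end{enumerate}
Dini continuity implies (H), because $\frac12\omega(t)\log(1/t)\leq\int_t^{\sqrt t}\omega(s)\,ds/s$. We say that a locally bounded function $w$ \emph{vanishes to infinite order at} $x_0$ if
\begin{equation}\label{van}
\int_{B(x_0,r)}|w|\,dx = O(r^N)\quad\mbox{as } r\to0,\ \mbox{for every } N.
\end{equation}

\medskip

Here are our two results.

\begin{thm}\label{main}
Let $u$ and $v$ be solutions of \eqref{CMA} in a connected open subset $\Omega$ of $\C^n$. Assume that $u$ satisfies (H) and that $v$ is smooth. If $u-v$ vanishes to infinite order at a point of $\Omega$, and in particular if $u=v$ on a nonempty open set, then $u\equiv v$.
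\end{thm}

\begin{thm}\label{fail}
Let $n\geq2$ and $f=1$. For each of the following properties, there is a solution $u\not\equiv|z|^2$ of \eqref{CMA} in a polydisc which has that property:
\begin{enumerate}
\item[(i)] $u$ is bounded, and $u=|z|^2$ on a nonempty open set;
\item[(ii)] $u$ is continuous, and $u-|z|^2$ vanishes to infinite order at a point.
\end{enumerate}
\end{thm}

We know of no result in the literature, positive or negative, on unique continuation for singular solutions of \eqref{CMA}. Theorem~\ref{fail}(i) shows that the complex analogue of Mooney's theorem is false. Theorem~\ref{main}, on the other hand, applies to solutions which are not even H\"older continuous. For example, He's solution $2|z_1|(1+|z_2|^2)$ plus $(\log|z_1|)^{-2}$ is a subsolution for $f=1$ in $B_{1/2}\subseteq\C^2$. The solution with the same boundary values lies above it and vanishes on $\{z_1=0\}$, and by~\cite{C} its modulus of continuity is $O(|\log t|^{-2})$.

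\medskip

The plan of the proof of Theorem~\ref{main} comes from Armstrong and Silvestre~\cite{AS}, who treated uniformly elliptic equations. They observed that one needs regularity at just one point of the boundary of the set $W=\mathrm{int}\{u=v\}$, and that Savin's theorem~\cite{S} supplies it wherever $u-v$ is flat. They obtain flatness from the boundary Harnack inequality, at any point with an interior ball. That tool is unavailable here, and the enemy is a thin, deep trench in the graph of $u$, which integral norms hardly detect. We therefore work with about $r^{1-2n}$ interior balls of size $r$ at once. First we show that $u$ is flat in an integral sense around most of them. Then we lower the right side of the equation on these balls, which raises the solution by at least $cr$. We regularize the new solution at scale $r$ and slide it until it touches $u$ from below. By (H) the regularization costs only $o(r)$, and this forces the contact to occur next to one of our balls. There the regularized function is a flat lower barrier for $u$, so there is no trench.

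\medskip

We do not know whether the rate in (H) is optimal. In particular, we do not know whether the solution in Theorem~\ref{fail}(i) can be taken to be continuous. We also note that the integral form of \eqref{van} matters in Theorem~\ref{fail}(ii). If a continuous solution agrees with a smooth one to infinite order in the uniform norm, then Savin's theorem applies directly, and the two agree near the point.

\medskip

Section 2 collects the results we quote and proves two lemmas on the regularization. Theorem~\ref{main} is proved in Section 3, and Theorem~\ref{fail} in Section 4.

\section{Preliminaries}

The difference of two smooth solutions of \eqref{CMA} satisfies a linear elliptic equation whose coefficient matrix is the average of the cofactor matrices along the segment joining the two complex Hessians. Aronszajn's theorem~\cite{A} therefore gives the following.

\begin{prop}\label{linear}
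If $u$ and $v$ are smooth solutions of \eqref{CMA} in a connected open set, and $u-v$ vanishes to infinite order at a point, then $u\equiv v$.
\end{prop}

We reach the smooth setting by means of Savin's small perturbation theorem.

\begin{prop}[Savin \cite{S}]\label{savin}
There is $c_1=c_1(n)>0$ with the following property. If $u$ is a continuous solution and $v$ is a smooth solution of \eqref{CMA} in $B_1$, and
\begin{equation*}
\big\|v-|z|^2\big\|_{C^4(B_1)}+\|u-v\|_{L^\infty(B_1)}\leq c_1,
\end{equation*}
then $u$ is smooth in $B_{1/2}$.
\end{prop}

Indeed, let $\det_+$ be the product of the positive parts of the eigenvalues. Then $w=u-v$ is a viscosity solution of $\det_+(v_{i\bar j}+w_{i\bar j})-\det(v_{i\bar j})=0$. This operator is degenerate elliptic and vanishes at $w=0$. For small $D^2w$ it is uniformly elliptic and $C^2$, with bounds depending only on $n$. Thus \cite{S} gives $w\in C^{2,\alpha}(B_{1/2})$, and the Schauder estimates do the rest. The theorem has been applied to \eqref{CMA} in this way in~\cite{W,HS}.

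\medskip

We write $\MA(u_1,\dots,u_n)$ for the mixed Monge-Amp\`ere measure of locally bounded plurisubharmonic functions. It is normalized so that $\MA(u):=\MA(u,\dots,u)$ equals $\det(u_{i\bar j})\,dx$ for smooth $u$. The next proposition lists standard facts from~\cite{BT1,BT2}; see also~\cite{GZ}. Its last item is the Chern-Levine-Nirenberg inequality after one integration by parts.

\begin{prop}\label{BT}
Let $U\subseteq\C^n$ be bounded and open.
\begin{enumerate}
\item[(i)] If $u,w\in C(\overline U)$ are plurisubharmonic and $\MA(w)\geq\MA(u)$ in $U$, then $w-u$ attains its maximum on $\partial U$.
\item[(ii)] If $U$ is a ball and $0\leq g\in C(\overline U)$, then $\MA(u)=g\,dx$ has a plurisubharmonic solution $u\in C(\overline U)$ with any prescribed continuous boundary values.
\item[(iii)] Mixed Monge-Amp\`ere measures do not charge complex hypersurfaces. They converge weakly along locally uniformly convergent sequences, and along decreasing sequences with locally bounded limits.
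\item[(iv)] If $\chi\in C_c^\infty(U)$ and $w,u_1,\dots,u_n$ are bounded and plurisubharmonic in $U$, then
\begin{equation*}
\left|\int\chi\,\big(\MA(w,u_2,\dots,u_n)-\MA(u_1,\dots,u_n)\big)\right|\leq C_{\chi,U}\sup_U|w-u_1|\prod_{k=2}^n\sup_U|u_k|.
\end{equation*}
\end{enumerate}
\end{prop}

For a continuous plurisubharmonic $u$ and a continuous $F\geq0$, we write $\D[u]\geq F$ to mean $\MA(u)\geq F^n\,dx$. This condition is a family of linear inequalities; see~\cite{EGZ,GLZ}.

\begin{prop}\label{sub}
We have $\D[u]\geq F$ if and only if $\frac1n\tr\big(M\,(u_{i\bar j})\big)\geq F$ in the sense of distributions for every constant Hermitian matrix $M>0$ with $\det M=1$.
\end{prop}

In particular, $\D[u]\geq F$ implies $Lu\geq F$, where
\begin{equation*}
Lu:=\frac1n\sum_{k=1}^n u_{k\bar k}=\frac1{4n}\Delta u.
\end{equation*}
The inequality $\D[u]\geq F$ also survives mollification of both sides. If in addition $\D[w]\geq G$, then $\D[u+w]\geq F+G$ and
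\begin{equation}\label{mixed}
\MA(w,u,\dots,u)\geq GF^{n-1}\,dx.
\end{equation}
For smooth functions \eqref{mixed} is the inequality of arithmetic and geometric means, and the general case follows by mollification.

\medskip

We turn to the regularization. Fix a smooth, radial, radially nonincreasing function $\rho\geq0$ with $\int\rho=1$ and $\{\rho>0\}=B_1$, and put $\rho_t=t^{-2n}\rho(\cdot/t)$. If $u$ is plurisubharmonic, then $u*\rho_t(z)$ is a convex, nondecreasing function of $\log t$. For $u$ continuous and plurisubharmonic in an open set $U$, define
\begin{equation*}
\K_ru(z):=\min_{0<t\leq r}\left\{u*\rho_t(z)+16nr^2\log\frac rt\right\},\qquad z\in U_r:=\{z:\overline B(z,r)\subseteq U\}.
\end{equation*}
This is the Kiselman-Legendre transform. It is based on Kiselman's minimum principle~\cite{K}, and was developed as a regularization by Demailly~\cite{D}; see also~\cite{BeD}. It preserves order, and it commutes with the addition of pluriharmonic functions. The rescaling $u\mapsto r^{-2}u(x+r\,\cdot)$ turns $\K_r$ into $\K_1$. Its advantage over $u*\rho_r$ is that, if $u$ has modulus of continuity $\omega$, then
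\begin{equation}\label{close}
0\leq\K_ru-u\leq\omega(t)+16nr^2\log(1/t)\qquad\mbox{whenever } 0<t\leq r\leq1.
\end{equation}
We need to know that it preserves subsolutions, and that it retains a large Laplacian wherever $u*\rho_r$ has one.

\begin{lem}\label{kis}
There is $\gamma>0$, depending only on $n$ and $\rho$, such that the following holds for every continuous plurisubharmonic function $u$ in $U$.
\begin{enumerate}
\item[(i)] Suppose that $\D[u]\geq F$, where $F>0$ is smooth and $D^2\log F\geq-2AI$ for a constant $A\geq0$. Then $\K_ru$ is continuous and plurisubharmonic in $U_r$, and $\D[\K_ru]\geq e^{-Ar^2}F$.
\item[(ii)] Suppose that $\D[u]\geq b$ for a constant $0<b\leq1$. Then
\begin{equation*}
L(\K_ru)\geq\min\big\{L(u*\rho_r),\,(1+\gamma)b\big\}\quad\mbox{in } U_r.
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $u$ is smooth, and hence strictly plurisubharmonic. Indeed, $\D[u*\rho_\delta]\geq F*\rho_\delta\geq e^{-A\delta^2}F$, and both conclusions pass to the limit $\delta\to0$ by locally uniform convergence.

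Set $\Psi(z,s)=u*\rho_{e^s}(z)$ and $H_y(\xi)=\sum u_{i\bar j}(y)\xi_i\bar\xi_j$. Since $\rho$ is radial,
\begin{equation*}
\Psi(z,\re\sigma)=\int u(z+e^\sigma\zeta)\rho(\zeta)\,d\zeta\qquad\mbox{for complex }\sigma.
\end{equation*}
The complex Hessian of this function of $(z,\sigma)$, at $\sigma=\log t$, is the form
\begin{equation}\label{form}
(\xi,\lambda)\mapsto\int H_{z+t\zeta}(\xi+\lambda t\zeta)\rho(\zeta)\,d\zeta.
\end{equation}
In particular $\Psi_{ss}>0$, so the minimum defining $V:=\K_ru$ is attained at a unique $t=t(z)$. By the implicit function theorem, $t(z)$ is locally the minimum of $r$ and a smooth function. As $DV(z)=D_z\Psi(z,\log t(z))$, we have $V\in C^{1,1}_{\mathrm{loc}}$. By Proposition~\ref{sub}, it is enough to check our inequalities almost everywhere.

On the open set $\{t<r\}$ we have $\Psi_s=16nr^2$, and differentiating gives $V_{i\bar j}=\Psi_{i\bar j}-\Psi_{is}\Psi_{s\bar j}/\Psi_{ss}$. This is the minimum of \eqref{form} over $\lambda$, and the minimizer is complex linear in $\xi$. Hence there is a complex linear functional $\ell$, depending on $z$, such that
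\begin{equation}\label{hess}
\sum V_{i\bar j}(z)\xi_i\bar\xi_j=\int H_{z+t\zeta}\big(\xi+\ell(\xi)\zeta\big)\rho(\zeta)\,d\zeta.
\end{equation}
Almost everywhere on $\{t=r\}$ we have $Dt=0$, so \eqref{hess} holds there with $\ell=0$. Thus $V$ is plurisubharmonic. The map $S_\zeta:\xi\mapsto\xi+\ell(\xi)\zeta$ has determinant $1+\ell(\zeta)$, so the concavity of $\det^{1/n}$ yields
\begin{equation}\label{detV}
\det(V_{i\bar j}(z))^{1/n}\geq\int F(z+t\zeta)\,|1+\ell(\zeta)|^{2/n}\rho(\zeta)\,d\zeta.
\end{equation}
By Jensen's inequality, the logarithm of the right side is at least
\begin{equation*}
(\log F)*\rho_t(z)+\frac2n\int\log|1+\ell(\zeta)|\,\rho(\zeta)\,d\zeta\geq\log F(z)-Ar^2.
\end{equation*}
This proves (i).

The function $\tau\mapsto|1+\tau|^{2/n}$ is subharmonic in $\C$, and strictly so near $0$. Hence $\int|1+\ell(\zeta)|^{2/n}\rho\,d\zeta$ is a nondecreasing function of $|\ell|$ which exceeds $1$ when $\ell\neq0$. Let $1+\gamma$ be its value at $|\ell|=1/2$, and note that $\gamma<1$. There are three cases in (ii). Almost everywhere on $\{t=r\}$ we have $LV=L(u*\rho_r)$. If $t<r$ and $|\ell|\geq1/2$, then \eqref{detV} with $F=b$ gives $LV\geq(1+\gamma)b$. If $t<r$ and $|\ell|<1/2$, then $\|S_\zeta^{-1}\|\leq2$ for $|\zeta|\leq1$, so \eqref{hess} gives $LV\geq\frac14(Lu)*\rho_t$. In this last case, put $\tilde\rho(\zeta)=\int_{|\zeta|}^\infty s\rho(s)\,ds$. Then $D\tilde\rho=-\zeta\rho$ and $\tilde\rho\leq\rho/2$, so
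\begin{equation*}
16nr^2=t\,\partial_t(u*\rho_t)=t^2\int\Delta u(z+t\zeta)\tilde\rho(\zeta)\,d\zeta\leq2nr^2\,(Lu)*\rho_t.
\end{equation*}
Therefore $LV\geq2\geq(1+\gamma)b$.
\end{proof}

The second lemma takes the place of the boundary Harnack inequality in~\cite{AS}. It says that contact from below with a regularized subsolution turns integral flatness into uniform flatness.

\begin{lem}\label{flat}
For each $\sigma>0$ there is $\delta>0$ with the following property. Let $u$ and $h$ be continuous and plurisubharmonic in $B_{16}$, and suppose that
\begin{enumerate}
\item[(a)] $\D[u]\geq1-\delta$, $\D[h]\geq1-\delta$, and $\int_{B_{16}}Lu\leq(1+\delta)|B_{16}|$;
\item[(b)] $\big|u-|z|^2\big|\leq\delta$ in $B_1$;
\item[(c)] $\K_1h\leq u$ in $B_{15}$, with equality at the origin.
\end{enumerate}
Then $\big|u-p-|z|^2\big|\leq\sigma$ in $B_{12}$ for some pluriharmonic function $p$.
\end{lem}

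\begin{proof}
Let $u_k,h_k$ satisfy the hypotheses with $\delta_k\to0$. It suffices to verify the conclusion along a subsequence.

Put $g_k=u_k-|z|^2$. By (a), the measures $Lg_k$ tend to zero in total variation. The nonnegative matrix-valued measures $((u_k)_{i\bar j})$ thus have bounded mass, and any weak limit has trace $n\,dx$. By Proposition~\ref{sub}, its density has determinant at least $1$, and so it is the identity matrix. Hence $\partial\bar\partial g_k\to0$ in distributions.

Let $N_k$ be the Newtonian potential of $\Delta g_k$, so that $N_k\to0$ in $L^1(B_{16})$ and $g_k-N_k$ is harmonic. The forms $i\partial\bar\partial(g_k-N_k)$ have harmonic coefficients and tend to zero in distributions, and therefore in $C^\infty(B_{16})$. On a ball, $i\partial\bar\partial$ maps the smooth real functions onto the smooth closed real $(1,1)$-forms. By the open mapping theorem, there are $q_k\to0$ in $C^\infty(B_{16})$ such that $p_k=g_k-N_k-q_k$ is pluriharmonic. By (b), $p_k\to0$ in $L^1(B_1)$, and so $p_k(0)\to0$. We subtract $p_k$ from $u_k$ and $h_k$, which preserves (a) and (c). Now
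\begin{equation*}
u_k\to|z|^2\ \mbox{ in } L^1_{\mathrm{loc}}(B_{16})\qquad\mbox{and}\qquad u_k(0)\to0.
\end{equation*}
By Hartogs' lemma, $u_k\leq|z|^2+o(1)$ uniformly on compact sets. It remains to bound $u_k$ from below.

Let $\beta=\int|\zeta|^2\rho\,d\zeta<1$. Since $h_k-(1-\delta_k)|z|^2$ is subharmonic, we have $h_k*\rho_t\geq h_k+(1-\delta_k)\beta t^2$. The function $(1-\delta_k)\beta t^2+16n\log(1/t)$ decreases on $(0,1]$, so (c) gives
\begin{equation*}
h_k+(1-\delta_k)\beta\leq\K_1h_k\leq u_k\ \mbox{ in } B_{15},\qquad h_k*\rho(0)\geq\K_1h_k(0)=u_k(0).
\end{equation*}
Thus the $h_k$ are locally bounded above in $B_{15}$, and their averages at the origin are bounded below. A subsequence converges in $L^1_{\mathrm{loc}}(B_{15})$ to a plurisubharmonic function $h$. The function $g=h+\beta-|z|^2$ is subharmonic and nonpositive, and $\int g\rho\geq0$. By the maximum principle, $g\equiv0$. Consequently, uniformly in $B_{12}$,
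\begin{equation*}
h_k*\rho\to|z|^2\qquad\mbox{and}\qquad\partial_t(h_k*\rho_t)\big|_{t=1}\to2\beta<16n.
\end{equation*}
By convexity in $\log t$, the minimum defining $\K_1h_k$ in $B_{12}$ is attained at $t=1$ for large $k$. Hence $u_k\geq h_k*\rho=|z|^2+o(1)$ in $B_{12}$.
\end{proof}

\section{The strong unique continuation property}

As in~\cite{AS}, the proof of Theorem~\ref{main} has two steps. The first, which contains most of the work, treats the case that $u=v$ on an open set. The second shows that agreement to infinite order at a point implies agreement near that point. Both end with an appeal to Propositions~\ref{savin} and~\ref{linear}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\ep>0$ be a small constant, depending only on $n$ and $\rho$, to be chosen below. Given $x_0\in\Omega$, we can make a complex affine change of variables taking $x_0$ to the origin, subtract a pluriharmonic polynomial from $u$ and $v$, and rescale, so as to have $\overline B_4\subseteq\Omega$ and
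\begin{equation}\label{norm}
\big\|v-|z|^2\big\|_{C^4(B_4)}\leq\ep,\qquad(1-\ep)I\leq(v_{i\bar j})\leq(1+\ep)I\quad\mbox{in } B_4.
\end{equation}
We call this \emph{normalizing at} $x_0$. It preserves the hypotheses, with a new $f=\det(v_{i\bar j})$. We put $F=f^{1/n}$, so that $|F-1|\leq\ep$, and choose $A\geq0$ with $D^2\log F\geq-2AI$ in $B_4$. Let $\omega$ be the modulus of continuity of $u$ on $\overline B_4$. By (H), there is a sequence $t_k\to0$ such that
\begin{equation}\label{tk}
\lambda_k\,\omega(t_k)\to0,\qquad\mbox{where }\lambda_k:=\log(1/t_k).
\end{equation}

\medskip

\noindent\emph{Step 1. Agreement on an open set.}

\medskip

Let $W$ be the interior of $\{u=v\}$. Suppose, for a contradiction, that $W$ is neither empty nor all of $\Omega$, and normalize at a point of $\Omega\cap\partial W$. Then $B_{1/2}$ meets both $W$ and the open set $\{u\neq v\}$. So it contains two balls of equal radius,
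\begin{equation*}
B(a,d)\subseteq W\qquad\mbox{and}\qquad B(a',d)\subseteq\Omega\setminus W.
\end{equation*}

We first select the scale. Put $\theta_k=\max\{(\lambda_k\omega(t_k))^{1/2},1/\lambda_k\}$ and $r=r_k=\theta_k/\lambda_k$. Then $\theta_k\to0$, and for large $k$ we have $r\geq\lambda_k^{-2}\geq t_k$, $\omega(t_k)\leq\theta_kr$ and $r^2\lambda_k=\theta_kr$. Setting $R=40r$, we deduce from \eqref{close} that
\begin{equation}\label{or}
\sup_{B_3}|\K_ru-u|+\sup_{B_3}|\K_Ru-u|=o(r)\qquad\mbox{as } k\to\infty.
\end{equation}
From now on $k$ is large. The positive constants $c$ and $C$ may depend on everything except $k$, while $C_0$ denotes constants depending only on $n$ and $\rho$. We fix $\chi\in C_c^\infty(B_2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$.

We claim that the open set
\begin{equation*}
Z:=\big\{x\in W\cap B_1: L(u*\rho_R)(x)>1+\sqrt\ep\big\}
\end{equation*}
satisfies
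\begin{equation}\label{Z}
|Z|=o(r).
\end{equation}
Let $V=\K_Ru$. By Lemma~\ref{kis}(i) and \eqref{mixed}, we have $\MA(V,u,\dots,u)\geq e^{-AR^2}f\,dx$ in $B_3$. By Lemma~\ref{kis}(ii), we have $LV\geq1+\sqrt\ep$ in $Z$, provided $\ep$ is small. Since $u=v$ in $Z$, it follows from \eqref{norm} that
\begin{equation*}
\MA(V,u,\dots,u)\geq(1-\ep)^{n-1}LV\geq\big((1+\ep)^n+\ep\big)\,dx\geq(f+\ep)\,dx\quad\mbox{in } Z,
\end{equation*}
again for small $\ep$. Proposition~\ref{BT}(iv) and \eqref{or} now give
\begin{equation*}
\ep|Z|-CR^2\leq\int\chi\,\big(\MA(V,u,\dots,u)-\MA(u)\big)\leq C\sup_{B_3}|V-u|=o(r),
\end{equation*}
which proves \eqref{Z}.

Next we choose the interior balls. For each $y$ orthogonal to $a'-a$ with $|y|<d/2$, the segment from $a+y$ to $a'+y$ contains a point at distance exactly $3r$ from $\C^n\setminus W$. Letting $y$ run through a maximal $2r$-separated set, we obtain at least $cr^{1-2n}$ such points $x_j\in B_{1/2}$, and the balls $B(x_j,r)$ are disjoint. By \eqref{Z}, only $o(r^{1-2n})$ of these balls are contained in $Z$, and we discard them. We are left with $x_1,\dots,x_J$, where $J\geq cr^{1-2n}$, and each $B(x_j,r)$ contains a point $y_j$ at which $L(u*\rho_R)\leq1+\sqrt\ep$. The measure $\mu=Lu-(1-\ep)\,dx$ is nonnegative, and $\mu*\rho_R(y_j)\leq2\sqrt\ep$. Since $B(x_j,18r)\subseteq B(y_j,R/2)$, we conclude that
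\begin{equation}\label{mass}
\mu\big(B(x_j,18r)\big)\leq C_0\sqrt\ep\,r^{2n},\qquad j=1,\dots,J.
\end{equation}

We now build the barrier. Take a continuous function $0\leq\eta\leq1$ with compact support in $\bigcup_jB(x_j,r)$ which equals $1$ on $\bigcup_jB(x_j,r/2)$. Let $h\in C(\overline B_2)$ be the plurisubharmonic solution of
\begin{equation*}
\MA(h)=(1-\ep\eta)^nf\,dx\ \mbox{ in } B_2,\qquad h=u\ \mbox{ on }\partial B_2.
\end{equation*}
By comparison, $u\leq h\leq\max_{\partial B_2}u$. Put $m=\max(h-u)$. Applying Proposition~\ref{BT}(iv) $n$ times, we find that
\begin{equation*}
cJr^{2n}\leq\int\chi\,\big(\MA(u)-\MA(h)\big)\leq Cm,
\end{equation*}
and therefore
\begin{equation}\label{m}
m\geq cr.
\end{equation}
In the annulus $1<|z|<2$ we have $\eta=0$, and comparing $h+\frac m3(|z|^2-4)$ with $u$ gives $h-u\leq\frac m3(4-|z|^2)$ there. Thus $m$ is attained in $\overline B_1$, and $h\leq u+6mr$ wherever $|z|\geq2-4r$.

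Consider
\begin{equation*}
\psi:=\K_rh+2Ar^2|z|^2\quad\mbox{on }\overline B_{2-2r}.
\end{equation*}
Since $\psi\geq h$, the maximum of $\psi-u$ is at least $m$. On $\partial B_{2-2r}$, by \eqref{or} and \eqref{m},
\begin{equation*}
\psi-u\leq(\K_ru-u)+6mr+8Ar^2<m.
\end{equation*}
Let $E=\bigcup_j\overline B(x_j,2r)$. If $z\notin E$, then $\overline B(z,r)$ misses the support of $\eta$. So Lemma~\ref{kis}(i) gives
\begin{equation*}
\D[\psi]\geq e^{-Ar^2}F+2Ar^2\geq F\quad\mbox{in } B_{2-2r}\setminus E.
\end{equation*}
By Proposition~\ref{BT}(i), the maximum of $\psi-u$ is attained at some $x\in E$, say $x\in\overline B(x_j,2r)$. Replacing $2Ar^2|z|^2$ by its tangent plane at $x$, we obtain a function $\hat h$, differing from $h$ by an affine function, such that
\begin{equation}\label{touch}
\K_r\hat h\leq u\ \mbox{ in } B_{2-2r},\quad\mbox{with equality at } x.
\end{equation}
By the choice of $x_j$,
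\begin{equation}\label{where}
r\leq\dist(x,\C^n\setminus W)\leq5r.
\end{equation}

Subtract the tangent plane of $v$ at $x$ from each of $u$, $v$ and $\hat h$, and apply the rescaling $w\mapsto r^{-2}w(x+r\,\cdot)$. Call the results $\tilde u$, $\tilde v$ and $\tilde h$. By \eqref{norm}, $\|\tilde v-|z|^2\|_{C^4(B_{16})}\leq C_0\ep$. The pair $\tilde u,\tilde h$ satisfies the hypotheses of Lemma~\ref{flat} with $\delta=C_0\sqrt\ep$. Indeed, (a) follows from the equations and \eqref{mass}, (b) holds because $\tilde u=\tilde v$ in $B_1$ by \eqref{where}, and (c) is \eqref{touch}. If $\ep$ is small enough, the lemma provides a pluriharmonic $p$ with
\begin{equation*}
|\tilde u-p-\tilde v|\leq c_1\quad\mbox{in } B_{12}.
\end{equation*}
Rescaling $B_{12}$ to $B_1$ divides this bound by $144$. So, for small $\ep$, Proposition~\ref{savin} applies to $\tilde u-p$ and $\tilde v$. This is our last requirement on $\ep$.

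We conclude that $u$ is smooth in $B(x,6r)$. Since $u=v$ in $B(x,r)$, Proposition~\ref{linear} gives $B(x,6r)\subseteq W$, contrary to \eqref{where}. Hence $W$ is empty or equal to $\Omega$.

\medskip

\noindent\emph{Step 2. Agreement to infinite order.}

\medskip

Suppose that $u-v$ vanishes to infinite order at $x_0$, and normalize at $x_0$. With $t_k$ and $\lambda_k$ as in \eqref{tk}, put $s=1/\lambda_k$ and $r=s^{1/3}$. For large $k$ we have $t_k<s<r/2$. By \eqref{van}, $\int_{B_{2r}}|u-v|\leq Cs^{2n+2}$. As $v$ is smooth, it follows that
\begin{equation*}
|u*\rho_s-v|+|u*\rho_{2s}-v|\leq Cs^2\quad\mbox{in } B_r.
\end{equation*}
In particular $u\leq u*\rho_s\leq v+Cs^2$ in $B_r$. In the other direction, convexity in $\log t$ gives
\begin{equation*}
u\geq u*\rho_{t_k}-\omega(t_k)\geq u*\rho_s-\frac{u*\rho_{2s}-u*\rho_s}{\log2}\,\log\frac s{t_k}-\omega(t_k)\geq v-Cs\quad\mbox{in } B_r.
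\end{equation*}
Thus $|u-v|\leq Cr^3$ in $B_r$. For large $k$, we may rescale $B_r$ to $B_1$ and apply Proposition~\ref{savin} to see that $u$ is smooth in $B_{r/2}$. By Proposition~\ref{linear}, $u=v$ in $B_{r/2}$, and by Step 1, $u\equiv v$ in $\Omega$.
\end{proof}

\section{The counterexamples}

Both examples are partial Legendre transforms of harmonic functions on $\R^3=\C\times\R$ with poles. This is the Gibbons-Hawking ansatz~\cite{GH}. Wang and Wang~\cite{WW2} used it, with the same building block and with infinitely many poles, to construct singular solutions of \eqref{CMA}, and Lemma~\ref{ansatz} is a variant of their construction. What we add is a choice of poles whose effects cancel. In part (i) this is done by Wolff's packing argument~\cite{Wo}.

For $(w,\tau)\in\C\times\R$, put $\varrho=(|w|^2+\tau^2)^{1/2}$ and
\begin{equation*}
G(w,\tau):=\tau\log(\tau+\varrho)-\varrho,
\end{equation*}
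with $G(0,0)=0$ and $G(0,\tau)=+\infty$ for $\tau<0$. Off the ray $\{w=0,\ \tau\leq0\}$, the function $G$ is harmonic and $G_{\tau\tau}=1/\varrho$. It is lower semicontinuous on $\R^3$, and its restriction to $\{\tau\geq0\}$ is continuous. Using $\tau+\varrho=|w|^2/(\varrho-\tau)$, we also see that $G$ is bounded below on $\{|w|\leq4\}$, and that
\begin{equation}\label{Glog}
|G(w,\tau)|\leq C\big(1+\big|\log|w|\big|\big)\quad\mbox{for } |w|,|\tau|\leq4.
\end{equation}
For $p=(a,b)$ in the set $P:=\{(a,b)\in\C\times\R:b\neq0\}$, define
\begin{equation*}
G_p(w,t):=G(w-a,\,|b|-t\sgn b).
\end{equation*}
This function is harmonic off the vertical ray which starts at $p$ and points away from the plane $\{t=0\}$.

\begin{lem}\label{ansatz}
Let $D\subseteq\{|w|<2\}$ be a disc, and let $\Phi_0$ be harmonic in $D\times\R$ with $\partial_t^2\Phi_0\geq1/2$. Let $p_j=(a_j,b_j)\in P$ satisfy $|a_j|\leq1$ and $|b_j|\leq3$, and let $c_j>0$ be summable. Set $\Phi=\Phi_0+\sum_jc_jG_{p_j}$. Then
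\begin{equation}\label{leg}
u(z_1,z_2):=4\max_{t\in\R}\big\{t\re z_2-\Phi(z_1,t)\big\}
\end{equation}
is a solution of $\det(u_{i\bar j})=1$ in $D\times\C$. It is continuous at each point for which $z_1$ is not a cluster point of the sequence $(a_j)$.
\end{lem}

\begin{proof}
Adding one constant to all the $G_{p_j}$ and adjusting $\Phi_0$, we may assume that $G_{p_j}\geq0$ on $D\times\R$. Let $\Phi_N=\Phi_0+\sum_{j\leq N}c_jG_{p_j}$, and define $u_N$ from $\Phi_N$ by \eqref{leg}. The function $\Phi(\cdot,0)$ is continuous, and
\begin{equation}\label{lower}
-4\Phi(z_1,0)\leq u\leq u_N\leq u_0.
\end{equation}
Since $\Phi_0$ is uniformly convex in $t$, all the maxima may locally be taken over one compact interval. As the $\Phi_N$ are lower semicontinuous and increase to $\Phi$, the $u_N$ are upper semicontinuous and decrease to $u$.

For fixed $w$, the $t$ for which $(w,t)$ lies on none of the first $N$ rays form an open interval containing $0$. The function $\Phi_N(w,\cdot)$ is continuous on the closure of this interval and infinite elsewhere. So the maximum defining $u_N$ is a supremum over points at which $\Phi_N$ is continuous. Hence $u_N$ is also lower semicontinuous. The same reasoning applies to $u$ when $z_1$ is not a cluster point of $(a_j)$, since the tail of the series then converges locally uniformly near $\{z_1\}\times\R$.

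Off the lines $\{z_1=a_j\}$, $j\leq N$, the function $u_N$ is smooth. Writing $\phi=\Phi_N$ and differentiating the relation $\re z_2=\phi_t(z_1,t)$, we get
\begin{equation*}
(u_N)_{1\bar1}=-4\phi_{w\bar w}+\frac{4|\phi_{wt}|^2}{\phi_{tt}},\qquad(u_N)_{1\bar2}=-\frac{2\phi_{wt}}{\phi_{tt}},\qquad(u_N)_{2\bar2}=\frac1{\phi_{tt}}.
\end{equation*}
This matrix has determinant $-4\phi_{w\bar w}/\phi_{tt}=1$ and is positive definite. Being continuous, $u_N$ is plurisubharmonic across the lines. By Proposition~\ref{BT}(iii), each $u_N$ is a solution, and so is $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fail}]
The transform \eqref{leg} of $\Phi_*=t^2/2-|w|^2/4$ is
\begin{equation*}
v=|z_1|^2+2(\re z_2)^2=|z|^2+\re(z_2^2).
\end{equation*}
It is enough to construct the examples in $D\times\C$, with $v$ in place of $|z|^2$. We then subtract $\re(z_2^2)$, add $|z_3|^2+\dots+|z_n|^2$, and restrict to a sufficiently large relatively compact polydisc.

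\medskip

\noindent\emph{Step 1. The bounded example.}

\medskip

Let $Q$ be the unit ball of $\R^3$ centered at $p_*=(0,2)$. By the Vitali covering theorem, almost all of $Q$ is covered by disjoint balls $Q_j\subseteq Q$ of radii less than $1/10$. Let $p_j=(a_j,b_j)$ be their centers, and put $c_j=|Q_j|/(4|Q|)$. If $|w|>1$, then $p\mapsto G_p(w,t)$ is harmonic near $\overline Q$. The mean value property gives
\begin{equation*}
\sum_jc_jG_{p_j}(w,t)=\frac1{4|Q|}\int_QG_p(w,t)\,dp=\frac14G_{p_*}(w,t)\qquad\mbox{for } |w|>1.
\end{equation*}
Take $D=\{|w-1|<1/2\}$ and $\Phi_0=\Phi_*-\frac14G_{p_*}$. Since $\partial_t^2G_{p_*}\leq2$ in $D\times\R$, Lemma~\ref{ansatz} provides a solution $u$, and $u=v$ wherever $|z_1|>1$. As the balls are small, some $a_j$ lies in $D$. Then $\Phi(a_j,t)=+\infty$ for $t>b_j$, so $u(a_j,z_2)$ grows at most linearly as $\re z_2\to+\infty$. Hence $u\not\equiv v$.

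\medskip

\noindent\emph{Step 2. The poles of the continuous example.}

\medskip

For $p\in P$, let $T_l(p)$ be the term of degree $l$ in the Taylor series of $G_p$ at the origin. It is a harmonic polynomial which depends continuously on $p\in P$ and is bounded for $|p|=1$. Since $G_{\lambda p}(\lambda\,\cdot)-\lambda G_p$ is affine,
\begin{equation}\label{homog}
T_l(\lambda p)=\lambda^{1-l}T_l(p)\qquad\mbox{for } l\geq2,\ \lambda>0.
\end{equation}
Consider the average of $G_p$ over $|p|=1$. It is harmonic in the unit ball and invariant under rotations about the $t$-axis. Its second derivative in $t$ is the Newtonian potential of the sphere, which is constant in the ball. An axially symmetric harmonic function is determined by its values on the axis, so the average is a quadratic polynomial. Therefore, for $l\geq3$, the function $T_l$ has mean zero on every sphere centered at the origin.

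Fix $k\geq3$, and let $\mathcal C_k$ be the convex cone generated by the vectors $(T_3(p),\dots,T_k(p))$, $p\in P$. By the mean zero property, a linear functional which is nonnegative on $\mathcal C_k$ vanishes on it. As the dimension is finite, it follows that $\mathcal C_k$ is a linear subspace. The exponents in \eqref{homog} are distinct, so $\mathcal C_k$ contains $(0,\dots,0,T_k(p))$ for every $p\in P$.

We now construct positive measures $\mu_3,\mu_4,\dots$, each with finite support in $P$, such that
\begin{equation}\label{mom}
\int T_l\,d(\mu_3+\dots+\mu_k)=0\qquad\mbox{for } 3\leq l\leq k.
\end{equation}
Suppose that the measures preceding $\mu_k$ have been chosen. By the previous paragraph, there is a positive measure $\nu$ with finite support in $P$ such that
\begin{equation*}
\int T_l\,d\nu=0\quad(3\leq l<k),\qquad\int T_k\,d\nu=-\sum_{3\leq i<k}\int T_k\,d\mu_i.
\end{equation*}
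We may assume that $\nu$ has atoms at $(0,1)$ and $(0,-1)$, since their contribution can be cancelled by further atoms. Let $\mu_k$ be $\lambda^{k-1}$ times the image of $\nu$ under $p\mapsto\lambda p$. By \eqref{homog}, we have \eqref{mom} for every $\lambda>0$. We take $\lambda$ so small that $\mu_k$ is supported in $\{|p|<1/k\}$ and
\begin{equation*}
\int|b|^{2-k}\,d\mu_k=\lambda\int|b|^{2-k}\,d\nu\leq2^{-k}.
\end{equation*}

Write a small multiple of $\sum_k\mu_k$ as $\sum_jc_j\delta_{p_j}$. Then $p_j\to0$, and
\begin{equation}\label{poles}
\sum_j\frac{c_j}{|p_j|}\leq\frac12,\qquad\sum_j\frac{c_j}{|b_j|^N}<\infty\ \mbox{ for all } N,\qquad\sum_jc_jT_l(p_j)=0\ \mbox{ for all } l\geq3.
\end{equation}
Moreover, the sequence includes points of the $t$-axis which approach the origin from both sides.

\medskip

\noindent\emph{Step 3. The continuous example.}

\medskip

The function $G_{p_j}$ is harmonic in the ball of radius $|b_j|$ about the origin, and bounded there uniformly in $j$. So the coefficients of $T_l(p_j)$ are at most $C_l|b_j|^{-l}$. We may thus define the harmonic polynomial
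\begin{equation*}
\Phi_0=\Phi_*-\sum_jc_j\big(T_0(p_j)+T_1(p_j)+T_2(p_j)\big),
\end{equation*}
which satisfies $\partial_t^2\Phi_0=1-\sum_jc_j/|p_j|\geq1/2$. Let $u$ be the solution given by Lemma~\ref{ansatz}, with $D$ the unit disc. It is continuous where $z_1\neq0$. The poles on the axis make $\Phi(0,t)=+\infty$ for all $t\neq0$, so $u(0,z_2)=-4\Phi(0,0)$ for all $z_2$. By \eqref{lower} and upper semicontinuity, $u$ is continuous at the points of $\{z_1=0\}$ as well. Since it is constant on this line, $u\not\equiv v$.

It remains to show that $u-v$ vanishes to infinite order at the origin. Fix $N\geq2$. By \eqref{poles},
\begin{equation*}
\Phi-\Phi_*=\sum_jc_j\Big(G_{p_j}-\sum_{l\leq N}T_l(p_j)\Big).
\end{equation*}
Let $r$ be small, $|w|\leq r$ and $|t|\leq2r$. If $|b_j|\geq6r$, then the $j$th term is bounded by $C_Nc_j(r/|b_j|)^{N}$, by Taylor's theorem. If $|b_j|<6r$, then it is bounded by $C_Nc_j\big(|b_j|^{-N}+\big|\log|w-a_j|\big|\big)$, by \eqref{Glog}. We also have
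\begin{equation*}
\sum_{|b_j|<6r}c_j|b_j|^{-N}\leq(6r)^N\sum_jc_j|b_j|^{-2N}\leq C_Nr^N.
\end{equation*}
Hence $e_r(w):=\sup_{|t|\leq2r}|\Phi-\Phi_*|(w,t)$ satisfies
\begin{equation}\label{er}
\int_{\{|w|<r\}}e_r\leq C_Nr^N.
\end{equation}

Now let $|z|<r$ and $s=\re z_2$, and note that $ts-\Phi_*(z_1,t)=\frac14v(z)-\frac12(t-s)^2$. If $e_r(z_1)<r^2/4$, then the concave function $t\mapsto ts-\Phi(z_1,t)$ is smaller at $t=s\pm r$ than at $t=s$. Its maximum is then attained in $[-2r,2r]$, and so $|u-v|(z)\leq4e_r(z_1)$. If $e_r(z_1)\geq r^2/4$, we simply use that $u-v$ is bounded near the origin. In both cases $|u-v|(z)\leq Cr^{-2}e_r(z_1)$. By \eqref{er}, $\int_{B_r}|u-v|\,dx\leq C_Nr^N$, and $N$ is arbitrary.
\end{proof}

\end{document}
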